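\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}{}[theorem]
\newtheorem{noname}[theorem]{}

\newcommand{\ba}{\backslash}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Excluded minors for branch-width and rank-width]{The size of the excluded minors for matroid branch-width and for rank-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Geelen, Gerards, Robertson, and Whittle bounds the size of an excluded minor for the matroids of branch-width at most $k$ by $(6^k-1)/5$, and Oum proved the corresponding bound for rank-width. This paper decides whether these exponential bounds can be replaced by polynomials. For matroids in general they cannot: when $k$ is large, there are doubly exponentially many excluded minors with at least $(6/5)^k$ elements. By contrast, an excluded minor that is representable over some field has $O(k^5)$ elements, and an excluded vertex-minor for rank-width at most $k$ has at most $k^2(k+1)(k+2)+1$ vertices. In neither case can the exponent be less than three. The upper bounds are proved by regarding each element as a line of a $2$-polymatroid and comparing the usual minor operations with compression.
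\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $k\ge 2$, and let $M$ be a minor-minimal matroid of branch-width greater than $k$. Geelen, Gerards, Robertson, and Whittle~\cite{ggrw} proved in 2003 that $M$ has at most $(6^k-1)/5$ elements. Oum~\cite{oum} adapted their argument to show that an excluded vertex-minor or pivot-minor for rank-width at most $k$ has at most $(6^{k+1}-1)/5$ vertices. As far as we know, no subexponential bound has appeared for either problem. Oum's bound is the one quoted in his recent determination~\cite{oum26} of the obstructions to rank-width at most two. In this paper, we settle whether polynomial bounds exist. They do for rank-width and for representable matroids, but not for matroids in general.

We begin with the definitions, referring to Oxley~\cite{oxbook} for undefined matroid terms. A {\it connectivity function} on a finite set $E$ is an integer-valued submodular function $\lambda$ on the subsets of $E$ with $\lambda(\emptyset)=0$ and $\lambda(X)=\lambda(E-X)$ for all $X$. Each edge of a cubic tree with leaf set $E$ displays a partition $(X,E-X)$. The {\it width} of $\lambda$ is the least $w$ for which some such tree displays only partitions with $\lambda(X)\le w$. It is zero when $|E|\le 1$. For a matroid $M$, let $\lambda_M(X)=r_M(X)+r_M(E-X)-r(M)$. As in \cite{ggrw}, the {\it branch-width} of $M$ is one more than the width of $\lambda_M$.

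Let $G$ be a simple graph with adjacency matrix $A$ over $GF(2)$. The {\it cut-rank} of a set $X$ of vertices is the rank of $A[X,V(G)-X]$, and the {\it rank-width} of $G$ is the width of the cut-rank function. The graph $G*v$ is obtained by complementing the subgraph induced on the neighbours of $v$. It has the same cut-rank function as $G$. For an edge $uv$, we write $G\wedge uv$ for $G*u*v*u$. A {\it vertex-minor} of $G$ is obtained by operations of the first kind and vertex deletions, and a {\it pivot-minor} by operations of the second kind and vertex deletions.

An example shows why representability should matter. Suppose that $M$ has rank $k$, that its ground set $E$ is not a union of three hyperplanes, and that $E-e$ is such a union for every element $e$. Then $M$ is an excluded minor for branch-width at most $k$; see Lemma~\ref{cover}. If $M$ is representable, each element $e$ gives a product of three linear forms that vanishes at every element except $e$. These cubic forms are linearly independent, so $|E|\le\binom{k+2}{3}$. Without a representation, we shall see that $|E|$ can be exponential in $k$.

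A typical excluded minor has rank much greater than $k$, so this argument does not apply to it. Our way round the difficulty can be phrased in the language of the splitter theorem for $2$-polymatroids of Oxley, Semple, and Whittle~\cite{osw}. Besides deletion and contraction, they use a third way to remove a line, introduced in \cite{oswww} and called {\it compression}: a point is placed freely on the line and contracted, and then the line is deleted. Every matroid $M$ gives a $2$-polymatroid with rank function $r_M+r_{M^*}$. In it, an element $e$ that is neither a loop nor a coloop is a line. When $M$ is represented, this line has two distinguished points, and contracting them produces $M\ba e$ and $M/e$. Deletion, contraction, and compression thus become instances of a single operation. Compressing a set of connectivity $w$ attaches to each of its elements a vector in a space of dimension $w$, whatever the rank of $M$. We apply the argument of the last paragraph to these vectors. Most of the work is needed because a distinguished point can lower a connectivity that a free point preserves.

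Several other ingredients are borrowed. The passage from connectivity functions to polymatroids is studied by Jowett, Mo, and Whittle~\cite{jmw}. Our linear-algebraic setting is that of Bouchet's isotropic systems~\cite{bou1,bou2} and Oum's Lagrangian chain-groups~\cite{oum12}. The link between tangles and covers by three hyperplanes appears in Hall~\cite{hall} and is used algorithmically by Korhonen and Oum~\cite{ko}. Counting by means of independent tensors goes back to Lov\'asz~\cite{lov}. Kratsch and Wahlstr\"om~\cite{kw} applied it to the vertices that are essential to minimum cuts, and He, Li, and Wahlstr\"om~\cite{hlw} saved a tensor factor for acyclic digraphs by making the relevant matrix triangular. The degeneration in Section~\ref{count} serves a similar purpose. Finally, the rank function in Section~\ref{large} is in the spirit of the matroids that Balcan and Harvey~\cite{bh} build from expanders.

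We can now state the main results. The first shows that the bound in \cite{ggrw} is best possible apart from the base of the exponential.

\begin{theorem}
\label{mainexp}
For all sufficiently large $k$, the class of matroids of branch-width at most $k$ has at least $2^{(6/5)^k}$ pairwise non-isomorphic excluded minors each having at least $(6/5)^k$ elements.
\end{theorem}

The bound in the next theorem does not depend on the field.

\begin{theorem}
\label{mainrep}
Let $k\ge 2$, and let $M$ be an excluded minor for the class of matroids of branch-width at most $k$. If $M$ is representable over some field, then
$$|E(M)|\le 6(k-1)\binom{k+2}{4}+1.$$
\end{theorem}

\begin{theorem}
\label{mainrw}
Let $k\ge 1$. For the class of graphs of rank-width at most $k$,
\begin{itemize}
\item[(i)] every excluded vertex-minor has at most $k^2(k+1)(k+2)+1$ vertices; and
\item[(ii)] every excluded pivot-minor has at most $6k\binom{k+3}{4}+1$ vertices.
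\end{itemize}
\end{theorem}

We have not determined the best exponents in the last two theorems. The following result shows that they are at least three.

\begin{theorem}
\label{maincubic}
Let $k\ge 3$. Some graphic excluded minor for branch-width at most $k$ has at least $\binom{k+1}{3}$ elements. Moreover, for rank-width at most $k-1$, some excluded vertex-minor and some excluded pivot-minor have at least $\binom{k+1}{3}$ vertices.
\end{theorem}

Section~\ref{prelim} sets up a common framework for matroids and graphs. Section~\ref{strat} reduces Theorems~\ref{mainrep} and \ref{mainrw} to a single statement and divides the proof of that statement into four steps. These steps are carried out in Sections~\ref{big}--\ref{count}. The constructions that prove Theorems~\ref{mainexp} and \ref{maincubic} are in Section~\ref{large}.

\section{Preliminaries}
\label{prelim}

Let $\lambda$ be a connectivity function on $E$. Symmetry and submodularity give
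\begin{equation}
\label{posi}
\lambda(X)+\lambda(Y)\ge\lambda(X-Y)+\lambda(Y-X).
\end{equation}
A {\it tangle of order $w+1$} is a collection $\T$ of sets $X$ with $\lambda(X)\le w$ such that
\begin{itemize}
\item[(T1)] if $\lambda(X)\le w$, then $X$ or $E-X$ is in $\T$;
\item[(T2)] $E$ is not a union of three members of $\T$; and
\item[(T3)] $E-e\notin\T$ for all $e$ in $E$.
\end{itemize}
Here and throughout, the sets in a union need not be distinct. The next result is due to Robertson and Seymour~\cite{rs}; see also \cite{ggrw2}.

\begin{theorem}
\label{duality}
Let $w\ge1$, and let $\lambda$ be a connectivity function on $E$ with $\lambda(\{e\})\le 1$ for all $e$. Then $\lambda$ has width greater than $w$ if and only if it has a tangle of order $w+1$.
\end{theorem}

Let $\F$ be a field. For each $e$ in $E$, let $V_e$ be a copy of $\F^2$ with the form $\langle(a,b),(c,d)\rangle=ad-bc$. For $X\subseteq E$, let $V_X$ be the orthogonal direct sum of the spaces $V_e$ with $e\in X$, viewed as a subspace of $V_E$. The $e$-coordinate of a vector $v$ is the member $v_e$ of $V_e$. A {\it Lagrangian} on $E$ is a subspace $L$ of $V_E$ with $L=L^{\perp}$. Equivalently, $\dim L=|E|$ and the form vanishes on $L$.

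Let $L_X=L\cap V_X$, and let $r(X)$ be the dimension of the projection of $L$ to $V_X$. Then $(E,r)$ is a $2$-polymatroid. The projection is the orthogonal complement of $L_X$ in $V_X$, and it is isomorphic to $L/L_{E-X}$. Thus we may define
$$\lambda_L(X)=r(X)-|X|=|X|-\dim L_X=|E-X|-\dim L_{E-X}.$$
This is a connectivity function with $\lambda_L(\{e\})\in\{0,1\}$ for all $e$. We usually write it as $\lambda$, and we call its width the {\it width} of $L$. Extending the field does not change $\lambda$, and we do this whenever it is convenient.

A {\it point on $e$} is a $1$-dimensional subspace $p$ of $V_e$. The {\it reduction} $L\circ p$ is obtained from $\{v\in L:v_e\in p\}$ by discarding the $e$-coordinate. In the $2$-polymatroid, this amounts to contracting a point that lies on $e$ and then deleting $e$. Reductions at different elements clearly commute. For $X\subseteq E-e$, let
$$W_e(X)=\{v_e: v\in L \text{ and $v$ vanishes on $X$}\}.$$
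This subspace of $V_e$ can only grow when $X$ is replaced by a subset.

\begin{lemma}
\label{local}
Let $p$ be a point on $e$. Then $L\circ p$ is a Lagrangian on $E-e$. If $\lambda_p$ denotes its connectivity function and $X\subseteq E-e$, then
\begin{itemize}
\item[(i)] $\dim W_e(X)=\lambda(X\cup e)-\lambda(X)+1$;
\item[(ii)] $\lambda_p(X)=\lambda(X\cup e)-1$ if $\lambda(\{e\})=1$ and $p\subseteq W_e(X)$, and $\lambda_p(X)=\lambda(X\cup e)$ otherwise; and
\item[(iii)] $\lambda_p(X)\le\min\{\lambda(X),\lambda(X\cup e)\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\dim W_e(X)=r(X\cup e)-r(X)$. Let $Y=E-(X\cup e)$. The space $\{v\in L_{Y\cup e}:v_e\in p\}$ has dimension $\dim L_Y+\dim(W_e(X)\cap p)$, and it maps onto $(L\circ p)\cap V_Y$ with kernel $L_{\{e\}}\cap p$. If $\lambda(\{e\})=1$, this kernel is zero. If $\lambda(\{e\})=0$, then $L_{\{e\}}$ equals the projection of $L$ to $V_e$, so $W_e(X)=L_{\{e\}}$. Hence the number
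$$|Y|-\dim((L\circ p)\cap V_Y)$$
is $\lambda(Y)-1$ if $\lambda(\{e\})=1$ and $p\subseteq W_e(X)$, and is $\lambda(Y)$ otherwise.

When $X=\emptyset$, it follows by (i) that this number is zero. Thus $L\circ p$ has dimension $|E|-1$. The form vanishes on $p$, so it vanishes on $L\circ p$. Hence $L\circ p$ is a Lagrangian, the displayed number is $\lambda_p(X)$, and (ii) holds. Applying (ii) to both $X$ and $Y$ gives (iii).
\end{proof}

The second part of the next lemma is a form of the Bixby--Coullard inequality; compare \cite{ggrw,oum}.

\begin{lemma}
\label{uncross}
Let $p$ and $q$ be distinct points on $e$, and let $X,Y\subseteq E-e$. Then
\begin{itemize}
\item[(i)] $\lambda_p(X)+\lambda(Y)\ge\lambda(X\cap Y)+\lambda_p(X\cup Y)$; and
\item[(ii)] $\lambda_p(X)+\lambda_q(Y)\ge\lambda(X\cap Y)+\lambda(X\cup Y\cup e)-1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\lambda(\{e\})=0$, then adding $e$ to a set does not change its connectivity, and both parts follow from submodularity. Suppose $\lambda(\{e\})=1$. For a subspace $U$ of $V_e$, let $L(X,U)=\{v\in L_{X\cup e}:v_e\in U\}$. The spaces $L(X,0)$, $L(X,p)$, and $L(X,V_e)$ have dimensions $|X|-\lambda(X)$, $|X|-\lambda_p(X)$, and $|X|+1-\lambda(X\cup e)$, respectively. Now $L(X,U)$ and $L(Y,U')$ meet in $L(X\cap Y,U\cap U')$, and their sum is contained in $L(X\cup Y,U+U')$. Taking $(U,U')$ to be $(p,0)$ and $(p,q)$ gives the result.
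\end{proof}

For each $f$ in $E$, choose a basis $a_f,b_f$ of $V_f$ over $\F$. Let the $\xi_f$ be independent indeterminates, and let $x_f$ be the point spanned by $a_f+\xi_fb_f$. We call the $x_f$ {\it free points}. To {\it compress} a set $D$ is to reduce at $x_f$ for every $f$ in $D$. We write $L\downarrow D$ for the result.

\begin{lemma}
\label{compress}
If $X\subseteq E-D$, then $\lambda_{L\downarrow D}(X)=\min\{\lambda(X\cup D'):D'\subseteq D\}$.
\end{lemma}

\begin{proof}
By induction, it suffices to treat the case $D=\{f\}$, with $L$ defined over a field over which $\xi_f$ is transcendental. Then $W_f(X)$ is defined over that field, so it contains $x_f$ if and only if it equals $V_f$. By Lemma~\ref{local}(i), this occurs precisely when $\lambda(X\cup f)=\lambda(X)+1$, and in that case $\lambda(\{f\})=1$. In every other case, $\lambda(X\cup f)\le\lambda(X)$. The result now follows from Lemma~\ref{local}(ii).
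\end{proof}

\section{The strategy of the proof}
\label{strat}

Both upper bounds are consequences of the following result.

\begin{theorem}
\label{mainlag}
Let $w\ge1$, and let $L$ be a Lagrangian on $E$ of width greater than $w$. Call a point $p$ {\em critical} if $L\circ p$ has width at most $w$.
\begin{itemize}
\item[(i)] If there are two critical points on every element, then $|E|\le 6w\binom{w+3}{4}+1$.
\item[(ii)] If there are three critical points on every element, then $|E|\le 6w\binom{w+2}{3}+1$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{mainrep}, assuming Theorem~\ref{mainlag}]
Let $C$ be the row space of a matrix representing $M$. Let $L$ consist of the vectors $((c_e,d_e):e\in E)$ with $c\in C$ and $d\in C^{\perp}$. Then $L$ is a Lagrangian with $r=r_M+r_{M^*}$, so $\lambda_L=\lambda_M$. Its reductions at the points $d_e=0$ and $c_e=0$ arise in the same way from representations of $M\ba e$ and $M/e$. Thus (i) applies with $w=k-1$.
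\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainrw}, assuming Theorem~\ref{mainlag}]
Let $A$ be the adjacency matrix of $G$, and let $L$ consist of the vectors $((z_v,(Az)_v):v\in V(G))$ with $z\in GF(2)^{V(G)}$. Then $L$ is a Lagrangian, and $\lambda_L$ is the cut-rank function of $G$. Over $GF(2)$, there are three points on each vertex $v$. If $v$ has a neighbour $u$, then the connectivity functions of the three reductions are the cut-rank functions of $G\ba v$, $(G*v)\ba v$, and $(G\wedge uv)\ba v$. This is Bouchet's description~\cite{bou2} of the elementary minors of an isotropic system; see also \cite{oum}. If $v$ is isolated, all three are the cut-rank function of $G\ba v$. Hence, with $w=k$, part (ii) of Theorem~\ref{mainlag} applies to an excluded vertex-minor, and part (i) applies to an excluded pivot-minor.
\end{proof}

From here until the end of Section~\ref{count}, we assume that $L$ has width greater than $w$ and that there are at least two critical points on every element. We may suppose that the given critical points are defined over $\F$. By Theorem~\ref{duality}, $\lambda$ has a tangle $\T$ of order $w+1$. The first step, taken in Section~\ref{big}, allows us to work inside one member of $\T$.

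\begin{noname}
\label{Step1}
There is a member $S$ of $\T$ with $|E|\le 6|S|+1$.
\end{noname}

We fix such a set $S$. For $X\subseteq S$, let
$$\kappa(X)=\min\{\lambda(F):X\subseteq F\subseteq S\}.$$
Let $e\in S$, let $p$ be a point on $e$, and let $X\subseteq S-e$. We say that $X$ is {\it remote} from $e$ if $\kappa(X)<\kappa(X\cup e)$, and that $X$ is {\it $p$-tight} if $\lambda_p(X)<\kappa(X\cup e)$. Remote sets play the part of the hyperplanes in the example in Section~\ref{intro}. What a critical point supplies, as we show in Section~\ref{tight}, is a cover by tight sets.

\begin{noname}
\label{Step2}
If $p$ is a critical point on an element $e$ of $S$, then $S-e$ is a union of three $p$-tight sets.
\end{noname}

The final count can accommodate only one tight set. Accordingly, we say that $p$ is {\it $c$-covering} if $S-e$ is the union of one $p$-tight set and $c$ sets that are remote from $e$. In Section~\ref{remote}, we cross the covers given by two critical points to get the following.

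\begin{noname}
\label{Step3}
If $p$ and $q$ are distinct critical points on an element of $S$, then both are $4$-covering, and at least one is $3$-covering.
\end{noname}

The last step, in Section~\ref{count}, is where compression is used.

\begin{noname}
\label{Step4}
If there are two $c$-covering points on every element of $S$, then $|S|\le w\binom{w+c-1}{c}$.
\end{noname}

\section{Finding a large member of the tangle}
\label{big}

The argument in this section is essentially the one that produces the base six in \cite{ggrw}.

\begin{proof}[Proof of \ref{Step1}]
Let $n=|E|$. As $L$ has width at least two, $n\ge4$. Take distinct critical points $p$ and $q$ on an element $e$. A cubic tree with at least two leaves has an edge with at least a third of the leaves on each side. Hence $E-e$ has partitions $(X,X')$ and $(Y,Y')$, with every part of size at least $(n-1)/3$, such that $\lambda_p(X)\le w$ and $\lambda_q(Y)\le w$. By Lemma~\ref{uncross}(ii),
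$$\lambda(X\cap Y)+\lambda(X'\cap Y')\le 2w+1 \quad\text{and}\quad \lambda(X\cap Y')+\lambda(X'\cap Y)\le 2w+1.$$
From each inequality, choose a set of connectivity at most $w$. The union of the two chosen sets is one of $X$, $X'$, $Y$, and $Y'$. Thus the larger of them, $Z$ say, has at least $(n-1)/6$ elements, as does $E-Z$. By (T1), one of $Z$ and $E-Z$ is in $\T$.
\end{proof}

\section{Covering by three tight sets}
\label{tight}

Throughout this section, $p$ is a point on an element $e$ of $S$. We first give a way to recognize tight sets.

\begin{lemma}
\label{either}
Let $Y\subseteq E-e$. If $Y\cap S$ is not $p$-tight, then there is a set $Z$ with $Y\cup e\subseteq Z\subseteq Y\cup S$ and $\lambda(Z)\le\lambda_p(Y)$.
\end{lemma}

\begin{proof}
Assume there is no such set $Z$, and let $X=Y\cap S$. Then $\lambda(Y\cup e)>\lambda_p(Y)$. By Lemma~\ref{local}(ii), we have $\lambda(Y\cup e)=\lambda_p(Y)+1$ and $\lambda(\{e\})=1$, while $p\subseteq W_e(Y)\subseteq W_e(X)$. Hence $\lambda_p(X)=\lambda(X\cup e)-1$. If $X\cup e\subseteq F\subseteq S$, then
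$$\lambda(F)+\lambda(Y\cup e)\ge\lambda(X\cup e)+\lambda(Y\cup F),$$
and, by assumption, $\lambda(Y\cup F)\ge\lambda_p(Y)+1=\lambda(Y\cup e)$. Thus $\lambda(F)\ge\lambda(X\cup e)>\lambda_p(X)$, so $X$ is $p$-tight.
\end{proof}

The next lemma is a restatement of \ref{Step2}.

\begin{lemma}
\label{threetight}
If $S-e$ is not a union of three $p$-tight sets, then $L\circ p$ has width greater than $w$.
\end{lemma}

\begin{proof}
Call a set $Y$ {\it slight} if $Y-S$ is contained in a member of $\T$. Since $S\in\T$, the complement of a slight set cannot be in $\T$, by (T2). Therefore

\begin{sublemma}
\label{slight}
every slight set $Y$ with $\lambda(Y)\le w$ is in $\T$.
\end{sublemma}

Let $\T'$ consist of the slight subsets $Y$ of $E-e$ with $\lambda_p(Y)\le w$. By Theorem~\ref{duality}, it is enough to prove that $\T'$ is a tangle of $\lambda_p$.

\begin{sublemma}
\label{t13}
$\T'$ satisfies {\rm (T1)} and {\rm (T3)}.
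\end{sublemma}

Let $(Y,Y')$ be a partition of $E-e$ with $\lambda_p(Y)\le w$. By hypothesis, we may assume that $Y\cap S$ is not $p$-tight. Take $Z$ as in Lemma~\ref{either}. Then $Z$ or $E-Z$ is in $\T$, so $Y$ or $Y'$ is slight. This gives (T1). For $f$ in $E-e$, the set $\{f\}$ is in $\T$. If $E-\{e,f\}$ were slight, then $S$, $\{f\}$, and one further member of $\T$ would cover $E$. Thus \ref{t13} holds.

Suppose that $E-e$ is the union of members $Y_1$, $Y_2$, and $Y_3$ of $\T'$. Choose them to minimize $\sum\lambda_p(Y_i)$ and, subject to that, $\sum|Y_i|$. If two of them meet, then (\ref{posi}) allows us to remove their intersection from one of the two without increasing its connectivity. Hence the three sets are disjoint. We may assume that $Y_1\cap S$ is not $p$-tight. By Lemma~\ref{either}, there is a set $Z$ with $Y_1\cup e\subseteq Z\subseteq Y_1\cup S$ and $\lambda(Z)\le\lambda_p(Y_1)$. By \ref{slight}, $Z\in\T$.

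\begin{sublemma}
\label{rest}
$Y_i-Z\in\T$ for each $i$ in $\{2,3\}$.
\end{sublemma}

Let $Y_0=Z-(Y_i\cup e)$. This set is slight and contains $Y_1$. By the choice of the cover, $\lambda_p(Y_0)\ge\lambda_p(Y_1)\ge\lambda(Z)$. Applying Lemma~\ref{uncross}(i) to $Y_i$ and $E-Z$ gives
$$\lambda_p(Y_i)+\lambda(Z)\ge\lambda(Y_i-Z)+\lambda_p(Y_0).$$
Thus $\lambda(Y_i-Z)\le w$, and \ref{rest} follows from \ref{slight}.

The members $Z$, $Y_2-Z$, and $Y_3-Z$ of $\T$ now cover $E$; a contradiction. Hence $\T'$ satisfies (T2).
\end{proof}

\section{Replacing tight sets by remote sets}
\label{remote}

In this section, $p$ and $q$ are distinct points on an element $e$ of $S$, and `remote' means `remote from $e$'.

\begin{lemma}
\label{corners}
Let $X$ be $p$-tight and $Y$ be $q$-tight. Then
\begin{itemize}
\item[(i)] $X\cap Y$ is remote; and
\item[(ii)] at least one of $X-Y$ and $Y-X$ is remote.
\end{itemize}
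\end{lemma}

\begin{proof}
We have $\lambda_p(X)<\kappa(X\cup e)\le\lambda(X\cup e)\le\lambda_p(X)+1$. Hence $\kappa(X\cup e)=\lambda(X\cup e)$. By submodularity, it follows that

\begin{sublemma}
\label{shrink}
$\lambda(F\cap(X\cup e))\le\lambda(F)$ for all $F\subseteq S$.
\end{sublemma}

Moreover, by Lemma~\ref{local}(ii), $\lambda(\{e\})=1$ and $p\subseteq W_e(X)$. Thus

\begin{sublemma}
\label{inherit}
$p\subseteq W_e(A)$ and $\lambda_p(A)=\lambda(A\cup e)-1$ for all $A\subseteq X$.
\end{sublemma}

The corresponding statements hold for $Y$ and $q$. Two applications of \ref{shrink} give $\kappa((X\cap Y)\cup e)=\lambda((X\cap Y)\cup e)$. By \ref{inherit}, $W_e(X\cap Y)=V_e$. Hence, by Lemma~\ref{local}(i), $\lambda(X\cap Y)=\lambda((X\cap Y)\cup e)-1$, and (i) holds.

By \ref{shrink}, there are sets $A$ and $B$ with $X-Y\subseteq A\subseteq X$ and $Y-X\subseteq B\subseteq Y$ such that $\lambda(A\cup e)=\kappa((X-Y)\cup e)$ and $\lambda(B\cup e)=\kappa((Y-X)\cup e)$. Now $A-B$ contains $X-Y$, and $B-A$ contains $Y-X$. Using \ref{inherit}, and then Lemma~\ref{uncross}(ii) for $A$ and $E-(B\cup e)$, we get
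\begin{align*}
\kappa((X-Y)\cup e)+\kappa((Y-X)\cup e)&=\lambda_p(A)+\lambda_q(B)+2\\
&\ge\lambda(A-B)+\lambda(B-A)+1\\
&\ge\kappa(X-Y)+\kappa(Y-X)+1.
\end{align*}
This proves (ii).
\end{proof}

\begin{proof}[Proof of \ref{Step3}]
By \ref{Step2}, $S-e$ is the union of $p$-tight sets $X_1,X_2,X_3$, and is also the union of $q$-tight sets $Y_1,Y_2,Y_3$. In a $3\times3$ array, colour the cell $(i,j)$ red if $X_i-Y_j$ is remote, and blue otherwise. If $(i,j)$ is blue, then $Y_j-X_i$ is remote, by Lemma~\ref{corners}(ii).

If row $i$ has no red cell, then $S-e$ is the union of $X_i$ and the three remote sets $Y_j-X_i$, so $p$ is $3$-covering and hence $4$-covering. If every row has a red cell, then, by Lemma~\ref{corners}(i), each $X_i$ is a union of two remote sets $X_i\cap Y_j$ and $X_i-Y_j$, so again $p$ is $4$-covering. By symmetry, $q$ is $4$-covering.

Now assume that neither point is $3$-covering. We have seen that every row has a red cell. If $(i,j)$ is the only red cell in row $i$, then $S-e$ is the union of $Y_j$, the remote set $X_i-Y_j$, and the two remote sets $Y_{j'}-X_i$ with $j'\ne j$. This makes $q$ a $3$-covering point. Hence every row has at least two red cells. Interchanging the roles of $p$ and $q$, of rows and columns, and of the two colours, we find that every column has at least two blue cells. The array then has at least twelve cells; a contradiction.
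\end{proof}

\section{Counting by compression}
\label{count}

We begin by turning tight sets into vectors. The bases that define the free points in the next lemma are arbitrary.

\begin{lemma}
\label{vector}
Let $e\in S$, let $p$ be a point on $e$, possibly $x_e$, and let $X$ be $p$-tight. Then, over $\F(\xi_f:f\in S)$, there is a vector $v$ in $L$ such that $v$ vanishes on $X$, the coordinate $v_e$ spans $p$, and $v_f\in x_f$ for all $f$ in $S-e$.
\end{lemma}

\begin{proof}
Let $D=S-(X\cup e)$ and $L'=L\downarrow D$. By Lemma~\ref{compress}, $\lambda_{L'}(X\cup e)=\kappa(X\cup e)$. Since $L'\circ p=(L\circ p)\downarrow D$, Lemma~\ref{local}(iii) gives
$$\lambda_{L'\circ p}(X)\le\lambda_p(X)<\lambda_{L'}(X\cup e).$$
By Lemma~\ref{local}(ii), some vector of $L'$ vanishes on $X$ and has an $e$-coordinate that spans $p$. By the definition of $L'$, this vector extends to the required member of $L$.
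\end{proof}

\begin{lemma}
\label{base}
Suppose that two distinct points are given on each element of $S$. Then one of them, $q_e$, can be chosen for each $e$ so that no non-zero vector $v$ of $L_S$ has $v_e\in q_e$ for all $e$ in $S$.
\end{lemma}

\begin{proof}
We make the choices one at a time. Suppose they have been made on a subset $D$ of $S$ so that the assertion holds with $D$ in place of $S$. Take $e$ in $S-D$, and assume that both choices at $e$ fail for $D\cup e$. Then $L_{D\cup e}$ contains vectors $v$ and $v'$ with $v_f,v'_f\in q_f$ for all $f$ in $D$ such that $v_e$ and $v'_e$ span distinct points. Thus $\langle v,v'\rangle=\langle v_e,v'_e\rangle\ne0$; a contradiction.
\end{proof}

Since $\lambda(S)\le w$, the next lemma establishes \ref{Step4}.

\begin{lemma}
\label{dimension}
Let $d=\lambda(S)$. If there are two $c$-covering points on every element of $S$, then $|S|\le d\binom{d+c-1}{c}$.
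\end{lemma}

\begin{proof}
Choose $c$-covering points $q_e$ as in Lemma~\ref{base}, enlarging $\F$ if necessary so that they are defined over it. Choose the basis $a_e,b_e$ of $V_e$ so that $a_e$ spans $q_e$. Write the projection to $V_S$ of a vector $v$ of $L$ as $\sum_{e\in S}(\alpha_ea_e+\beta_eb_e)$, and regard $\alpha$ and $\beta$ as column vectors indexed by $S$.

The space $Q=\bigoplus_{e\in S}q_e$ is its own orthogonal complement in $V_S$, and $L_S\cap Q=0$. Taking orthogonal complements, we see that $Q$ and the projection of $L$ together span $V_S$. Hence the map $v\mapsto\beta$ is onto. The projection of $L$ has dimension $|S|+d$. Therefore there are matrices $A$ and $C$ over $\F$, with $C$ having $d$ columns, such that every $v$ in $L$ satisfies
\begin{equation}
\label{coords}
\alpha=A\beta+Cz
\end{equation}
for some $z$. This remains true over every extension field.

Let $\Xi$ be the diagonal matrix with entries $\xi_f$, and let $U(\xi)$ be the column space over $\F(\xi)$ of $(I-A\Xi)^{-1}C$. Then $\dim U(\xi)\le d$. Note that every entry of $(I-A\Xi)^{-1}$ is a rational function that is defined at $\xi=0$.

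\begin{sublemma}
\label{exact}
If $R$ is remote from $e$, then some vector in $U(\xi)$ is one at $e$ and zero on $R$.
\end{sublemma}

Choose $X$ with $R\subseteq X\subseteq S$ and $\lambda(X)=\kappa(R)$. As $R$ is remote, $e\notin X$ and
$$\lambda_{x_e}(X)\le\lambda(X)<\kappa(R\cup e)\le\kappa(X\cup e).$$
Thus $X$ is $x_e$-tight. The vector given by Lemma~\ref{vector}, suitably scaled, has $\alpha_e=1$ and $\beta=\Xi\alpha$, and $\alpha$ is zero on $R$. By (\ref{coords}), $\alpha\in U(\xi)$. Thus \ref{exact} holds.

\begin{sublemma}
\label{approx}
If $X$ is $q_e$-tight, then there is a vector $u$ in $U(\xi)$ whose entries on $X\cup e$ are defined at $\xi=0$, where they take the value one at $e$ and zero on $X$.
\end{sublemma}

This time Lemma~\ref{vector} gives a vector with $\alpha_e=1$ and $\beta_e=0$, with $\alpha$ zero on $X$, and with $\beta_f=\xi_f\alpha_f$ for all $f\ne e$. Thus $\beta=\Xi\alpha-\xi_e\delta_e$, where $\delta_e$ is the unit vector at $e$. By (\ref{coords}), the vector
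$$u=\alpha+\xi_e(I-A\Xi)^{-1}A\delta_e$$
is in $U(\xi)$. The second summand vanishes at $\xi=0$, so \ref{approx} holds.

The entries of $u$ outside $X\cup e$ may have poles at $\xi=0$. We shall multiply them by zeros that do not depend on $\xi$. To this end, let $\eta=(\eta_f:f\in S)$ be a second family of indeterminates, independent of the first. For each $e$ in $S$, write $S-e$ as the union of a $q_e$-tight set $X_e$ and remote sets $R_{e,1},\dots,R_{e,c}$. Take $u_e$ in $U(\xi)$ as in \ref{approx} for $X_e$, and take $u_{e,i}$ in $U(\eta)$ as in \ref{exact} for $R_{e,i}$. Define an $S\times S$ matrix $N$ over $\F(\xi,\eta)$ by
$$N(e,f)=u_e(f)\,u_{e,1}(f)\cdots u_{e,c}(f).$$

If $f$ is in some $R_{e,i}$, then $N(e,f)=0$. Otherwise, $f\in X_e\cup e$, and the last $c$ factors lie in $\F(\eta)$. Hence every entry of $N$ is defined at $\xi=0$, and there $N$ is the identity matrix. Thus $N$ has rank $|S|$.

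On the other hand, fix bases of $U(\xi)$ and $U(\eta)$. Each row of $N$ is a linear combination of entrywise products of one member of the first basis and a multiset of $c$ members of the second. There are at most $d\binom{d+c-1}{c}$ such products, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainlag}]
By \ref{Step3}, there are two $4$-covering points on every element of $S$. If an element of $S$ carries three critical points, then, by \ref{Step3} again, at most one of them fails to be $3$-covering. Thus \ref{Step4} applies with $c=4$ in case (i), and with $c=3$ in case (ii). The theorem now follows from \ref{Step1}.
\end{proof}

\section{Large excluded minors exist}
\label{large}

It remains to prove the two lower bounds. First we justify the example from the introduction.

\begin{lemma}
\label{cover}
Let $k\ge2$, and let $M$ be a matroid on $E$ of rank at most $k$. Suppose that $E$ is not a union of three sets of rank less than $k$, but that $E-e$ is such a union for every $e$. Then $M$ is an excluded minor for branch-width at most $k$.
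\end{lemma}

\begin{proof}
The hypotheses imply that $M$ is loopless and has rank $k$. Let $\T$ be the collection of sets of rank less than $k$. Each member $X$ has $\lambda_M(X)<k$. If both $X$ and $E-X$ are spanning, then $\lambda_M(X)=k$, so (T1) holds. Condition (T2) is assumed, and it implies (T3) because singletons are in $\T$. By Theorem~\ref{duality}, $\lambda_M$ has width at least $k$.

For every $e$, the matroid $M/e$ has rank $k-1$, so $\lambda_{M/e}$ has width at most $k-1$. Moreover, $E-e$ has a partition into at most three sets of rank less than $k$. Take a cubic tree in which each of these sets is the leaf set of its own branch. Every edge displays a subset of one of the three sets, so $\lambda_{M\ba e}$ has width at most $k-1$.
\end{proof}

For the next two lemmas, let $k$ be large, let $t=\lfloor k/3\rfloor$, and let $E$ be a set of size $n=\lfloor 3^{t/2}\rfloor$. Let $I=E\times\{1,2,3\}$. A {\it system} is a family $(H_i:i\in I)$ such that, for each $e$, the sets $H_{(e,1)}$, $H_{(e,2)}$, and $H_{(e,3)}$ are disjoint and have union $E-e$. There are $3^{n(n-1)}$ systems. For $J\subseteq I$, let $H_J=\bigcap_{i\in J}H_i$, where $H_{\emptyset}=E$. A triple of members of $I$, not necessarily distinct, is {\it full} if it consists of $(e,1)$, $(e,2)$, and $(e,3)$ for some $e$.

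\begin{lemma}
\label{random}
For large $k$, at least half of all systems have the following properties.
\begin{itemize}
\item[(i)] If $|J|>t$, then $|H_J|\le t$.
\item[(ii)] If $(i_1,i_2,i_3)$ is not full, then $|E-(H_{i_1}\cup H_{i_2}\cup H_{i_3})|\ge 3k$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a system uniformly at random. The probability that $t+1$ given sets $H_i$ all contain $t+1$ given elements is either zero or $3^{-(t+1)^2}$. As $3n^2\le3^{t+1}$, the probability that (i) fails is at most
$$\binom{3n}{t+1}\binom{n}{t+1}3^{-(t+1)^2}\le\frac{1}{((t+1)!)^2}.$$

Fix a triple that is not full. Each element other than the first coordinates of its members avoids all three sets with probability at least $2/9$, and these events are independent. Hence (ii) fails with probability at most $(3n)^3n^{3k}(7/9)^{n-3k-3}$. Since $n$ grows exponentially with $k$, both bounds tend to zero.
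\end{proof}

\begin{lemma}
\label{build}
For each system satisfying {\rm (i)} and {\rm (ii)} of Lemma~\ref{random}, there is a rank-$k$ excluded minor for branch-width at most $k$ that has ground set $E$ and has every $H_i$ as a hyperplane.
\end{lemma}

\begin{proof}
For $J\subseteq I$ and $X\subseteq E$, let $\phi_J(X)=k-|J|+|X-H_J|$. Define
$$\rho(X)=\min\bigl(\{|X|\}\cup\{\phi_J(X):|J|\le t\}\bigr).$$

\begin{sublemma}
\label{ismatroid}
$\rho$ is the rank function of a matroid $M$ of rank at most $k$.
\end{sublemma}

Clearly $\rho(\emptyset)=0$ and $\rho(E)\le\phi_{\emptyset}(E)=k$. Adding an element increases $\rho$ by zero or one. By considering the contribution of each element, we see that
\begin{align*}
\phi_J(X)+|Y|&\ge\phi_J(X\cup Y)+|X\cap Y|, \text{ and}\\
\phi_J(X)+\phi_K(Y)&\ge\phi_{J\cap K}(X\cup Y)+\phi_{J\cup K}(X\cap Y).
\end{align*}
Suppose $|J|,|K|\le t$. If $|J\cup K|>t$, then (i) gives $\phi_{J\cup K}(Z)\ge k-2t+|Z|-t\ge|Z|$ for all $Z$. Thus $\phi_{J\cup K}\ge\rho$ in every case. The displayed inequalities and the modularity of cardinality now show that $\rho$ is submodular. Hence \ref{ismatroid} holds.

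Call an index $i$ {\it close} to $X$ if $|X-H_i|<k$.

\begin{sublemma}
\label{close}
If $\rho(X)<k$, then some index is close to $X$. If $i$ is the only such index, then $X\subseteq H_i$.
\end{sublemma}

If $|X|<k$, every index is close to $X$. Otherwise, $|X-H_J|<|J|\le t$ for some $J$. Then $J$ is non-empty, and all of its members are close to $X$. If $J=\{i\}$, then $X\subseteq H_i$. Thus \ref{close} holds.

Suppose $E=X_1\cup X_2\cup X_3$, where each $X_s$ has rank less than $k$. By (ii), every choice of indices close to $X_1$, $X_2$, and $X_3$, respectively, is a full triple. Changing one member of a full triple gives a triple that is not full. Hence each $X_s$ has a unique close index $i_s$, and $X_s\subseteq H_{i_s}$. But the sets indexed by a full triple do not cover $E$; a contradiction. On the other hand, $\rho(H_i)\le\phi_{\{i\}}(H_i)=k-1$ for all $i$. By Lemma~\ref{cover}, $M$ is an excluded minor, and it has rank $k$.

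Finally, suppose that $X$ properly contains $H_i$ and $\rho(X)<k$. By \ref{close}, some index $i'\ne i$ is close to $X$. Replace $i$ by $i'$ in the full triple containing $i$. The resulting three sets miss at most $k$ elements, contradicting (ii). Therefore $H_i$ is a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainexp}]
A rank-$k$ matroid on $E$ has at most $n^k$ hyperplanes, so it arises from at most $n^{3kn}$ systems. By Lemmas~\ref{random} and \ref{build}, the number of pairwise non-isomorphic $n$-element excluded minors is at least
$$\frac{3^{n(n-1)}}{2\,n^{3kn}\,n!},$$
which exceeds $2^n$ for large $k$. As $3^{1/6}>6/5$, we also have $n\ge(6/5)^k$ for large $k$.
\end{proof}

For the last proof, we use two facts about graphs. A graph with a tangle of order $\theta\ge3$, in the sense of Robertson and Seymour~\cite{rs}, has branch-width at least $\theta$. A graph with a cycle of length at least two has the same branch-width as its cycle matroid; this was proved by Hicks and McMurray~\cite{hm} and by Mazoit and Thomass\'e~\cite{mt}.

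\begin{proof}[Proof of Theorem~\ref{maincubic}]
Begin with a complete graph on a set $Q$ of $k+1$ vertices. For each $3$-element subset $T$ of $Q$, add $3k+1$ new vertices, each with neighbourhood $T$, and let $E_T$ be the set of edges meeting these new vertices. Call the resulting graph $G$, and let $M=M(G)$ and $E=E(G)$.

For each separation $(A,B)$ of $G$ of order at most $k$, exactly one side contains all of $Q$. Call the other side small. Suppose $G$ is the union of small sides $A_1$, $A_2$, and $A_3$. Choose $z_i$ in $Q-V(A_i)$ for each $i$, and choose a $3$-element set $T$ with $\{z_1,z_2,z_3\}\subseteq T\subseteq Q$. One of the $3k+1$ vertices added for $T$ lies in none of the three separators. It belongs to some $A_i$, and hence so do all of its neighbours, including $z_i$; a contradiction. Thus the small sides define a tangle of order $k+1$, so $\lambda_M$ has width at least $k$.

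Let $\lambda'$ be a connectivity function on a subset $E'$ of $E$ such that
\begin{equation}
\label{dominate}
\lambda'(X\cap E')\le\lambda_M(X)\quad\text{for all }X\subseteq E.
\end{equation}
We show that if $\lambda'$ has width at least $k$, then $E'$ meets every $E_T$, and so $|E'|\ge\binom{k+1}{3}$. Assume that $E'$ avoids $E_T$, where $T=\{z_1,z_2,z_3\}$. Partition $E-E_T$ into pieces, each being a single edge within $Q$ or the three edges at a new vertex. Every piece avoids some $z_i$. Form a cubic tree with leaf set $E-E_T$ that has three branches at a central vertex, where the $i$th branch consists of pieces avoiding $z_i$, and each piece is the leaf set of a sub-branch. Every edge of the tree displays a set $X$ that lies within one piece or is a union of pieces avoiding some $z_i$. At most $\max\{3,k\}=k$ vertices meet both $X$ and $E-X$, so $\lambda_M(X)\le k-1$. Restricting the tree to $E'$ and using (\ref{dominate}), we find that $\lambda'$ has width at most $k-1$, as required.

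The connectivity function of every minor of $M$ satisfies (\ref{dominate}). Taking a minimal minor of branch-width greater than $k$ proves the first assertion. A fundamental graph of $M$ has cut-rank function $\lambda_M$ (see \cite{oum}), and the cut-rank function of each of its vertex-minors satisfies (\ref{dominate}). Taking a vertex-minor and a pivot-minor of rank-width at least $k$, each with as few vertices as possible, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bh} M.-F. Balcan and N. J. A. Harvey, Submodular functions: learnability, structure, and optimization, {\it SIAM J. Comput.} {\bf 47} (2018), 703--754.

\bibitem{bou1} A. Bouchet, Isotropic systems, {\it European J. Combin.} {\bf 8} (1987), 231--244.

\bibitem{bou2} A. Bouchet, Graphic presentations of isotropic systems, {\it J. Combin. Theory Ser. B} {\bf 45} (1988), 58--76.

\bibitem{ggrw} J. F. Geelen, A. M. H. Gerards, N. Robertson, and G. P. Whittle, On the excluded minors for the matroids of branch-width $k$, {\it J. Combin. Theory Ser. B} {\bf 88} (2003), 261--265.

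\bibitem{ggrw2} J. Geelen, B. Gerards, N. Robertson, and G. Whittle, Obstructions to branch-decomposition of matroids, {\it J. Combin. Theory Ser. B} {\bf 96} (2006), 560--570.

\bibitem{hall} D. Hall, A characterization of tangle matroids, {\it Ann. Comb.} {\bf 19} (2015), 125--130.

\bibitem{hlw} Z. He, J. Li, and M. Wahlstr\"om, Near-linear-time, optimal vertex cut sparsifiers in directed acyclic graphs, in {\it 29th European Symposium on Algorithms}, LIPIcs {\bf 204}, 2021.

\bibitem{hm} I. V. Hicks and N. B. McMurray, Jr., The branchwidth of graphs and their cycle matroids, {\it J. Combin. Theory Ser. B} {\bf 97} (2007), 681--692.

\bibitem{jmw} S. Jowett, S. Mo, and G. Whittle, Connectivity functions and polymatroids, {\it Adv. in Appl. Math.} {\bf 81} (2016), 1--12.

\bibitem{ko} T. Korhonen and S. Oum, Branch-width of connectivity functions is fixed-parameter tractable, arXiv:2601.04756, 2026.

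\bibitem{kw} S. Kratsch and M. Wahlstr\"om, Representative sets and irrelevant vertices: new tools for kernelization, {\it J. ACM} {\bf 67} (2020), Article 16.

\bibitem{lov} L. Lov\'asz, Flats in matroids and geometric graphs, in {\it Combinatorial Surveys}, Academic Press, London, 1977, pp. 45--86.

\bibitem{mt} F. Mazoit and S. Thomass\'e, Branchwidth of graphic matroids, in {\it Surveys in Combinatorics 2007}, Cambridge University Press, 2007, pp. 275--286.

\bibitem{oum} S. Oum, Rank-width and vertex-minors, {\it J. Combin. Theory Ser. B} {\bf 95} (2005), 79--100.

\bibitem{oum12} S. Oum, Rank-width and well-quasi-ordering of skew-symmetric or symmetric matrices, {\it Linear Algebra Appl.} {\bf 436} (2012), 2008--2036.

\bibitem{oum26} S. Oum, The excluded vertex-minors and pivot-minors for rank-width at most two, arXiv:2607.23101, 2026.

\bibitem{oxbook} J. Oxley, {\it Matroid Theory}, Second edition, Oxford University Press, New York, 2011.

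\bibitem{oswww} J. Oxley, C. Semple, and G. Whittle, A wheels-and-whirls theorem for $3$-connected $2$-polymatroids, {\it SIAM J. Discrete Math.} {\bf 30} (2016), 493--524.

\bibitem{osw} J. Oxley, C. Semple, and G. Whittle, A splitter theorem for $3$-connected $2$-polymatroids, arXiv preprint, June 2017.

\bibitem{rs} N. Robertson and P. D. Seymour, Graph minors. X. Obstructions to tree-decomposition, {\it J. Combin. Theory Ser. B} {\bf 52} (1991), 153--190.

\end{thebibliography}

\end{document}
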